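\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,array,longtable}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ok}{\overline{k}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
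\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Periods, logarithms and $E$-values]{Periods and logarithms of Drinfeld modules over the field of $E$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be a Drinfeld module of any rank over the algebraic closure of $\FF_q(\theta)$. We show that its periods, quasi-periods, and logarithms of algebraic points acquire no new algebraic relations over the field generated by the values of all additive $E$-functions at algebraic points. More generally, the periods of $t$-motives are linearly disjoint from a larger field, built from rapidly converging orbits of rational maps. This proves a function field analogue of the conjecture that periods and $E$-values are algebraically independent of each other.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the ground field over which periods and logarithms of Drinfeld modules are algebraically independent. We replace the algebraic closure of $\FF_q(\theta)$ by a field of infinite transcendence degree. It contains the values at algebraic points of all Drinfeld exponentials, of the Carlitz--Bessel function, and of entire hypergeometric series. The proof has two parts. We first show that an orbit of Frobenius is algebraically independent of orbits of rational maps that grow at other rates. We then pass from orbits to values by a transcendence criterion in an ultrapower of $\CC_\infty$.

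Chang and Papanikolas \cite{CP1} proved the algebraic independence of periods, quasi-periods, and logarithms for rank $2$ Drinfeld modules without complex multiplication in odd characteristic. They later treated all Drinfeld modules \cite{CP2}. Namoijam \cite{Namoijam} added hyperderivatives, and Maurischat and Namoijam \cite{MN} have studied periods of several Drinfeld modules and of Anderson modules. The ground field in these theorems is algebraic over $\FF_q(\theta)$. The closest earlier result in our direction is due to Denis \cite{Denis95}: for $q\geq 3$, the Carlitz period and the value of the Carlitz exponential at $1$ are algebraically independent.

\subsection{Periods and logarithms of Drinfeld modules}
Let $q$ be a power of a prime $p$ and put $k:=\FF_q(\theta)$. Let $\CC_\infty$ be the completion of an algebraic closure of $k_\infty:=\FF_q((1/\theta))$, with $|\theta|=q$, and let $\ok$ be the algebraic closure of $k$ in it. Write $\tau$ for the $q$-th power map. A Drinfeld $\FF_q[t]$-module of rank $r$ over $\ok$ is given by
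\[
\rho_t=\theta+\kappa_1\tau+\dots+\kappa_r\tau^r,\qquad \kappa_j\in\ok,\quad\kappa_r\neq0.
\]
Its exponential is the entire $\FF_q$-linear series $\exp_\rho(X)=X+\cdots$ satisfying $\exp_\rho(\theta X)=\rho_t(\exp_\rho(X))$. The kernel $\Lambda_\rho$ is the period lattice. We write $K_\rho$ for the fraction field of $\{c\in\CC_\infty: c\Lambda_\rho\subseteq\Lambda_\rho\}$. For $j\geq1$, the quasi-periodic function $F_{\tau^j}$ is the entire $\FF_q$-linear series without linear term such that
\[
F_{\tau^j}(\theta X)-\theta F_{\tau^j}(X)=\exp_\rho(X)^{q^j}.
\]

\begin{theorem}[Chang--Papanikolas {\cite[Thm.~1.2.3]{CP2}}]\label{T:CP}
Let $\rho$ be a Drinfeld $\FF_q[t]$-module of rank $r$ over $\ok$. Suppose that $\lambda_1,\dots,\lambda_m\in\CC_\infty$ are linearly independent over $K_\rho$ and that each $\exp_\rho(\lambda_i)$ lies in $\ok$. Then the $rm$ quantities
\begin{equation}\label{E:Quantities}
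\lambda_i,\ F_\tau(\lambda_i),\ \dots,\ F_{\tau^{r-1}}(\lambda_i),\qquad 1\leq i\leq m,
\end{equation}
are algebraically independent over $\ok$.
\end{theorem}

\subsection{Algebraic independence over the field of $E$-values}
For additive functions, the operator $f(X)\mapsto f(\theta X)-\theta f(X)$ plays the role of differentiation. This suggests the following analogue of Siegel's $E$-functions. Unlike Yu's $E_q$-functions \cite{Yu86}, it is defined by a functional equation.

\begin{definition}
An \emph{$E$-function} is an entire series $f(X)=\sum_{i\geq0}a_iX^{p^i}$, with $a_i\in\ok$, such that for some $\mu\in\ok$ with $|\mu|>1$ the series
\[
f(\mu^aX)^{p^b},\qquad a,b\geq0,
\]
are linearly dependent over $\ok$. We let $\cE$ be the field generated over $\ok$ by all $f(\alpha)$, where $f$ is an $E$-function and $\alpha\in\ok$.
\end{definition}

The multiplier $\mu$ may vary with $f$. If a finitely generated $\ok[\tau]$-module of entire additive series over $\ok$ is stable under $X\mapsto\mu X$, then all its elements are $E$-functions. Thus $\exp_\rho$ and $F_{\tau^j}$ are $E$-functions for every $\rho$ over $\ok$. So is each hypergeometric series
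\[
\sum_{i\geq0}c_iX^{q^i},\qquad c_0=1,\quad c_i=R(\theta^{q^i})\,c_{i-1}^q,
\]
where $R\in\ok(T)$ has negative degree and no pole at $\theta^q,\theta^{q^2},\dots$. The choice $R=1/(T-\theta)$ gives the Carlitz exponential $\exp_C$, and $R=-1/(T-\theta)^2$ gives the Carlitz--Bessel function. By Thiery's Lindemann--Weierstrass theorem \cite{Thiery}, $\cE$ has infinite transcendence degree over $\ok$.

Our first result is the following (see Theorem~\ref{T:LogMain}).

\begin{theorem}\label{Thm1}
Under the hypotheses of Theorem~\ref{T:CP}, the $rm$ quantities \eqref{E:Quantities} are algebraically independent over $\cE$. In particular, if $r=2$, $K_\rho=k$, and $\omega_1,\omega_2$ is a basis of $\Lambda_\rho$, then
\[
\omega_1,\ \omega_2,\ F_\tau(\omega_1),\ F_\tau(\omega_2)
\]
are algebraically independent over $\cE$.
\end{theorem}

\subsection{Periods and orbit values}\label{S:Defs}
Theorem~\ref{Thm1} comes from a statement about two larger fields. For a series or rational function $f$ in $t$, let $f^{(i)}$ be obtained by raising its coefficients to the power $q^i$.

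\begin{definition}
A \emph{period vector} is a column $\psi$ of power series in $t$, with coefficients in a finite extension of $k_\infty$ and converging at $t=\theta$, such that $\psi^{(1)}=B\psi$ for some $B\in\GL_N(\ok(t))$. We require $B^{(i)}$ to be defined and invertible at $t=\theta$ for all $i\geq0$. We let $\cP$ be the algebraic closure in $\CC_\infty$ of the field generated over $\ok$ by the entries of all such $\psi(\theta)$.
\end{definition}

The field $\cP$ contains the periods of all rigid analytically trivial Anderson $t$-motives over $\ok$, as well as the quantities \eqref{E:Quantities} (see \S\ref{S:App}). To define the second field, put $v:=-\log_q|\cdot|$, and let $h$ be the logarithmic height on a finite extension $K\subseteq\ok$ of $k$ (see \S\ref{S:Notation}).

\begin{definition}
Let $(S_i)$ be positive real numbers tending to infinity. An \emph{orbit of scale $(S_i)$} is a sequence of pairs $e_i=(T_i,w_i)$ of tuples over $K$, defined for large $i$, with the following properties.
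\begin{itemize}
\item There is a tuple $\Theta$ of rational functions over $K$, regular at every $e_i$, with $\Theta(e_i)=e_{i+1}$.
\item We have $h(T_i)=o(S_i)$, $h(w_i)=O(S_i)$, and $v(w_i)\geq cS_i$ for some $c>0$.
\end{itemize}
The tuples may be empty. An element $\eta\in\CC_\infty$ is an \emph{orbit value of scale $(S_i)$} if there are such an orbit, vectors $y_i\in K^N$ with $h(y_i)=O(S_i)$, and a vector $G\in K(T)[[w]]^N$ such that
\begin{equation}\label{E:Expansion}
\lim_{d\to\infty}\ \liminf_{i\to\infty}\ \frac{v\bigl(\eta-y_i\cdot G_{<d}(T_i,w_i)\bigr)}{S_i}=\infty.
\end{equation}
Here $G_{<d}$ is the part of $G$ of degree less than $d$ in $w$, and each coefficient of $G$ is assumed regular at $T_i$ for large $i$.
\end{definition}

We let $\cF$ be the algebraic closure in $\CC_\infty$ of the field generated over $\ok$ by all orbit values whose scale is of one of two types:
\begin{itemize}
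\item[(F)] $S_i=iQ^i$, where $Q>1$ is a power of $p$;
\item[(I)] $S_{i+1}/S_i\to\beta$, where $\beta>1$ and $\log\beta/\log p$ is irrational.
\end{itemize}
Type (F) is the growth of the Carlitz factorials, and it accounts for all of $\cE$. Further examples of both types appear in \S\ref{S:Examples}. The main theorem is as follows (see Proposition~\ref{P:EOrbit} and Theorem~\ref{T:Disjoint}).

\begin{theorem}\label{Thm2}
The field $\cF$ contains $\cE$, and $\cP$ and $\cF$ are linearly disjoint over $\ok$. In particular, $\cP\cap\cE=\ok$.
\end{theorem}

Periods are themselves orbit values of scale $(Q^i)$. Hence neither the factor $i$ in (F) nor the irrationality in (I) can be omitted (see Remark~\ref{R:Sharp}). Theorem~\ref{T:Measure} gives a quantitative form of the disjointness. We do not treat values of $E$-functions at transcendental points, and we do not determine the relations inside $\cF$.

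\subsection{Classical periods and $E$-values}
It is conjectured that a number which is a value both of a Siegel $E$-function and of a $G$-function at algebraic points is algebraic (see \cite{FR}). One expects, more strongly, that periods and $E$-values are linearly disjoint over $\overline{\QQ}$. This is open even for the pair $\pi$, $e$, and Theorem~\ref{Thm2} contains its analogue for $t$-motives. For values of Mahler functions in characteristic $0$, independence theorems with a similar form have been proved by Adamczewski and Faverjon \cite{AF1,AF3}.

\subsection{Outline of the paper}
In \S\ref{S:Prelim} we write periods as values of power series along an orbit of Frobenius. This idea is due to Denis \cite{Denis06}; see also Pellarin \cite{Pellarin} and Estienne \cite{Estienne}. We then show that $E$-values are orbit values of type (F).

In \S\ref{S:Orbits} we run finitely many orbits at speeds that keep their heights comparable, as is done for Mahler systems in \cite{AF1}. We show that the Frobenius orbit is then transcendental over the others. The first step is a Noetherian argument of the kind used in the dynamical Mordell--Lang problem \cite{BGT}.

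The theorems are proved in \S\ref{S:AlgInd}. We work in an ultrapower with rescaled heights, a construction familiar from the theory of globally valued fields \cite{BDHS}. The auxiliary function is the one from Mahler's method, in the form used in \cite{AF1,AF2}. Theorem~\ref{T:CP} enters only at the end, to deduce Theorem~\ref{Thm1} from Theorem~\ref{Thm2}.

\section{Periods and $E$-functions}\label{S:Prelim}

\subsection{Notation and preliminaries}\label{S:Notation}\

\begin{longtable}{p{0.5truein}@{\hspace{5pt}$=$\hspace{5pt}}p{4.2truein}}
$K$ & a finite extension of $k$ in $\ok$, enlarged when needed.\\
$v(x)$ & the least valuation of an entry of the tuple or matrix $x$.\\
$h(x)$ & the degree over $\FF_q$ of the least effective divisor of $K$ that bounds the poles of all entries of $x$.\\
$x^{[p]}$ & the tuple of $p$-th powers of the entries of $x$.
\end{longtable}

For a polynomial $P$, we apply $v$ and $h$ to its tuple of coefficients. Enlarging $K$ multiplies $h$ by a constant. A principal divisor has degree $0$, so
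\begin{equation}\label{E:Liouville}
|v(x)|\leq h(x)=h(1/x),\qquad x\in K^\times.
\end{equation}
If $P$ has degree at most $d_j$ in its $j$-th variable, then
\begin{equation}\label{E:Height}
h\bigl(P(x_1,\dots,x_m)\bigr)\leq h(P)+\sum_j d_jh(x_j).
\end{equation}
We also have $h(x^{[p]})=ph(x)$, and $h(AA')\leq h(A)+h(A')$ for matrices. The height of a tuple is at most the sum of the heights of its entries.

\subsection{Periods along an orbit of Frobenius}

\begin{lemma}\label{L:Period}
Let $\psi$ be a period vector with $N$ entries. There exist $K$, a power $Q$ of $q$, an element $z\in K$ with $0<|z|<1$, a vector $\Gamma\in K[[X]]^N$ converging at $z$, and matrices $A_i\in\GL_N(K)$ such that for all $i\geq0$,
\[
\Gamma(z^{Q^i})=A_i\psi(\theta),\qquad h(A_i)+h(A_i^{-1})=O(Q^i).
\]
\end{lemma}

\begin{proof}
The coefficients of $\psi$ lie in a finite extension $\FF_Q((z))$ of $k_\infty$, say with $Q=q^e$. The uniformizer $z$ can be chosen in $\ok$. Indeed, this follows from Krasner's lemma for a separable extension, and a purely inseparable extension of a local field is generated by a $p$-power root of any uniformizer. Let $K$ contain $\FF_Q$, $z$, and the coefficients of $B$.

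Multiplying $\psi$ by a power of $z$ multiplies $B$ by a constant. So we may assume that
\[
\psi=\sum_{m,n\geq0}c_{mn}t^mz^n,\qquad c_{mn}\in\FF_Q^N.
\]
Since $\psi$ converges at $\theta$, the family $c_{mn}\theta^mz^n$ tends to $0$. Hence the inner sums in
\[
\Gamma(X):=\sum_{n}\Bigl(\sum_m c_{mn}\theta^m\Bigr)X^n
\]
are finite, and $\Gamma$ converges at $z$. Moreover,
\[
\Gamma(z^{Q^i})=\psi^{(ei)}(\theta)=B^{(ei-1)}(\theta)\cdots B^{(1)}(\theta)B(\theta)\psi(\theta).
\]
The matrix $B^{(j)}(\theta)$ and its inverse have height $O(q^j)$, which gives the bound.
\end{proof}

The lemma remains true when $Q$ is replaced by one of its powers. Convergence at $z$ gives a constant $C$ with
\begin{equation}\label{E:GammaTail}
v\bigl(\Gamma(u)-\Gamma_{<d}(u)\bigr)\geq d\bigl(v(u)-v(z)\bigr)-C,\qquad |u|\leq|z|,\quad d\geq1.
\end{equation}

\subsection{Taylor coefficients of $E$-functions}
Let $f=\sum a_iX^{p^i}$ be an $E$-function that is not a polynomial. Choose a non-trivial relation $\sum c_{ab}f(\mu^aX)^{p^b}=0$. After extracting $p$-th roots, we may assume that $c_{a0}\neq0$ for some $a$. Put $P_b(T):=\sum_a c_{ab}T^a$. Comparing coefficients of $X^{p^i}$ gives a recurrence
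\begin{equation}\label{E:Rec}
\sum_{b=0}^{s}P_b(\mu^{p^i})\,a_{i-b}^{p^b}=0,\qquad i\geq s.
\end{equation}
We have $P_0(\mu^{p^i})\neq0$ for large $i$. Therefore $s\geq1$, and all $a_i$ lie in one finite extension $K$ of $k$.

\begin{lemma}\label{L:Decay}
There is $c>0$ such that $v(a_i)\geq c\,ip^i$ for all large $i$.
\end{lemma}

\begin{proof}
Put $u_i:=v(a_i)/p^i$ and $\varepsilon:=-v(\mu)>0$. Since $f$ is entire, $u_i\to\infty$. For $P_b\neq0$ and $i$ large,
\[
v\bigl(P_b(\mu^{p^i})\bigr)=-\varepsilon p^i\deg P_b+O(1).
\]
Let $b_0$ be the largest index at which $\deg P_b$ is maximal. Isolate the term $b=b_0$ in \eqref{E:Rec}, with $i=j+b_0$. We find $C>0$ such that for large $j$,
\[
u_j\geq\min_{1\leq l\leq s}\min\{u_{j+l},\ \varepsilon+u_{j-l}\}-Cp^{-j}.
\]
The numbers $u'_j:=u_j+3Cp^{-j}$ then satisfy, for large $j$,
\[
u'_j\geq\min_{1\leq l\leq s}\min\bigl\{u'_{j+l}+\tfrac12Cp^{-j},\ \tfrac12\varepsilon+u'_{j-l}\bigr\}.
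\]
Let $m_n:=\min_{j\geq n}u'_j$, which is finite and attained. Apply the last inequality at an index $j\geq n$ where it is attained. Every term $u'_{j+l}+\frac12Cp^{-j}$ exceeds $m_n$, so $m_n\geq\frac12\varepsilon+m_{n-s}$ for large $n$. Thus $m_n$ grows at least linearly.
\end{proof}

\begin{proposition}\label{P:EOrbit}
The value of an $E$-function at an algebraic point is an orbit value of scale $(ip^i)$. In particular, $\cE\subseteq\cF$.
\end{proposition}

\begin{proof}
If $f(X)$ is an $E$-function, so is $f(\alpha X)$ for $\alpha\in\ok$. It is therefore enough to consider $f(1)$. Elements of $\ok$ are orbit values of every scale, so we may assume that $f$ is not a polynomial. Put
\[
T_i:=\mu^{p^i},\qquad w_i:=\bigl(a_i,a_{i-1}^p,\dots,a_{i-s+1}^{p^{s-1}}\bigr).
\]
By \eqref{E:Rec} there is a companion matrix $M\in\Mat_s(K(T))$ such that for large $i$,
\begin{equation}\label{E:EOrbit}
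T_{i+1}=T_i^p,\qquad w_{i+1}=M(T_i)\,w_i^{[p]}.
\end{equation}
Hence $h(T_i)=O(p^i)$ and $h(w_{i+1})\leq ph(w_i)+O(p^i)$, so that $h(w_i)=O(ip^i)$. Together with Lemma~\ref{L:Decay}, this shows that $(T_i,w_i)$ is an orbit of scale $(ip^i)$.

Iterating \eqref{E:EOrbit} gives $a_{i+l}=g_l(T_i,w_i)$, where $g_l\in K(T)[w]$ is homogeneous of degree $p^l$ in $w$. Take
\[
y_i:=(a_0+\dots+a_i,\ 1),\qquad G:=\Bigl(1,\ \sum_{l\geq1}g_l\Bigr).
\]
Then $h(y_i)\leq\sum_{j\leq i}h(a_j)=O(ip^i)$. If $p^l<d\leq p^{l+1}$, the difference in \eqref{E:Expansion} is $\sum_{j>i+l}a_j$. Its valuation is at least $cp^l\cdot ip^i$ by Lemma~\ref{L:Decay}, and \eqref{E:Expansion} follows.
\end{proof}

\subsection{Further orbit values}\label{S:Examples}
The following examples are not needed in the proofs, but they indicate the size of $\cF$.

(a) Let $D_0:=1$ and $D_i:=(\theta^{q^i}-\theta)D_{i-1}^q$. The Carlitz factorial of $n$ is $\Pi(n):=\prod D_i^{n_i}$, where the $n_i$ are the base $q$ digits of $n$. For $\alpha\in\ok$,
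\[
\sum_{n\geq0}\frac{\alpha^n}{\Pi(n)}=\prod_{i\geq0}\bigl(1+w_i+\dots+w_i^{q-1}\bigr),\qquad w_i:=\frac{\alpha^{q^i}}{D_i}.
\]
This value of a non-additive series is of type (F). One takes $T_i=\theta^{q^i}$, so that $w_{i+1}=w_i^q/(T_i^q-\theta)$. The first $i$ factors form $y_i$, and the remaining ones form $G(T_i,w_i)$.

(b) Let $P\in\ok[X]$ have degree $b\geq2$, not a power of $p$. Suppose that the iterates $P^{\circ i}(\alpha)$ of $\alpha\in\ok$ are non-zero and tend to infinity. Then $\sum_i1/P^{\circ i}(\alpha)$ is of type (I), with $S_i=b^i$ and $w_i=1/P^{\circ i}(\alpha)$. Here $y_i$ and $G$ record the partial sum and the tail, as in Proposition~\ref{P:EOrbit}.

(c) Let $x_0x_1\cdots$ be a fixed point of a primitive substitution $\varphi$ whose Perron eigenvalue $\beta$ is not a rational power of $p$. For any map $\gamma$ from the alphabet to $\FF_q$, the series $\sum_n\gamma(x_n)\theta^{-n}$ is of type (I), with $S_i=\beta^i$. Following Cobham (see \cite[\S2]{AF1}), one indexes coordinates by the letters $a$ and takes
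\[
w_{i,a}=\theta^{-|\varphi^i(a)|},\qquad G_a=\sum_{n:\,x_n=a}w_{x_0}\cdots w_{x_{n-1}},
\]
where $|\varphi^i(a)|$ is the length of the word. The coordinate $y_{i,a}$ is the polynomial in $1/\theta$ whose coefficients spell $\gamma(\varphi^i(a))$.

\section{Independence of the Frobenius orbit}\label{S:Orbits}

\subsection{Synchronized orbits}\label{S:Sync}
Fix $K$, a power $Q>1$ of $p$, and $z\in K$ with $0<|z|<1$. From now on $S_n:=nQ^n$. We consider orbits $(e_{j,i})_i$ over $K$ for $0\leq j\leq g$, with maps $\Theta_j$ and scales $(S_{j,i})_i$, as follows:
\begin{itemize}
\item $e_{0,i}=z^{Q^i}$, with $\Theta_0(X)=X^Q$ and $S_{0,i}=Q^i$;
\item $S_{1,i}=S_i$;
\item for $j\geq2$ the scale is of type (I), with limiting ratio $\beta_j$.
\end{itemize}
Put $\beta_0=\beta_1:=Q$. For large $n$ define
\[
i_j(n):=\max\{i: S_{j,i}\leq S_n\},\qquad x(n):=\bigl(e_{0,i_0(n)},\dots,e_{g,i_g(n)}\bigr).
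\]
The ratios $S_{j,i_j(n)}/S_n$ lie between two positive constants. Moreover,
\begin{equation}\label{E:Drift}
i_1(n)=n,\qquad i_0(n)-n\to\infty.
\end{equation}
For fixed $l\geq0$ we have $S_n/S_{n-l}\to Q^l$. Hence, for all large $n$,
\begin{equation}\label{E:Steps}
\Bigl|\,i_j(n)-i_j(n-l)-l\,\frac{\log Q}{\log\beta_j}\Bigr|\leq2.
\end{equation}
Each iterate $\Theta_j^b$ is a tuple of rational functions whose reduced denominators vanish at no $e_{j,i}$.

For a non-principal ultrafilter $\fu$ on $\NN$, let $K^\fu$ be the ultrapower of $K$. Its elements are sequences in $K$, identified when they agree on a member of $\fu$. We write $x=(x_0,\dots,x_g)$ for the class of $(x(n))_n$.

\subsection{Transcendence of the Frobenius coordinate}
A subset of $\NN$ is \emph{thick} if it contains arbitrarily long intervals.

\begin{proposition}\label{P:Frobenius}
Every thick set $\cN$ belongs to a non-principal ultrafilter $\fu$ for which $x_0$ is transcendental over $K(x_1,\dots,x_g)$.
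\end{proposition}

\begin{proof}
\textbf{Step 1:} We choose $\fu$ so that $K(x)$ has many endomorphisms. The sets
\[
\cN_c:=\{n\geq c:[n-c,n+c]\cap\NN\subseteq\cN\}
\]
are non-empty and decrease with $c$. Let $\mathfrak U$ be the set of ultrafilters containing all of them. These ultrafilters are non-principal, and $\mathfrak U$ is stable under the translations $n\mapsto n-l$.

For $\fu\in\mathfrak U$, let $\fp_\fu\subseteq K[\mathbf X]$ be the prime ideal of relations of $x$. It contains the proper ideal $J$ of polynomials that vanish on $x(\cN_c)$ for some $c$. Conversely, let $\fp$ be a minimal prime over $J$. The sets
\[
\{n\in\cN_c: R(x(n))\neq0\},\qquad c\geq1,\quad R\notin\fp,
\]
have the finite intersection property. An ultrafilter $\fu$ containing them satisfies $J\subseteq\fp_\fu\subseteq\fp$, so $\fp_\fu=\fp$. We can therefore choose $\fu'\in\mathfrak U$ with $\dim K[\mathbf X]/\fp_{\fu'}=\dim K[\mathbf X]/J$.

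For $l\geq0$, let $x^l$ be the class of $(x(n-l))_n$ over $K^{\fu'}$. Its ideal of relations is $\fp_{\fu'-l}$. By \eqref{E:Steps}, the difference $i_j(n)-i_j(n-l)$ has a constant value $a_j(l)$ on a member of $\fu'$. For $l'\leq l$ we have
\begin{equation}\label{E:Shift}
x_j^{l'}=\Theta_j^{a_j(l)-a_j(l')}(x_j^l).
\end{equation}
In particular $K(x^l)\supseteq K(x^0)$. By the choice of $\fu'$, the ideal $\fp_{\fu'-l}$ is then one of the finitely many minimal primes over $J$. Hence there is an infinite set $\Lambda$ of integers $l$ on which both $\fp_{\fu'-l}$ and $a_0(l)-l$ are constant.

Let $l_0:=\min\Lambda$ and $\fu:=\fu'-l_0$. For $l\in\Lambda$ with $l>l_0$, the tuples $x$, $x^{l_0}$, and $x^l$ have the same ideal of relations. By \eqref{E:Shift}, the field $\Omega:=K(x)$ therefore has a $K$-endomorphism $\sigma_l$ with
\[
\sigma_l(x_j)=\Theta_j^{b_j(l)}(x_j),\qquad b_j(l):=a_j(l)-a_j(l_0).
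\]
Here $b_0(l)=b_1(l)=l-l_0$. By \eqref{E:Steps}, as $l\to\infty$ in $\Lambda$,
\begin{equation}\label{E:Ratio}
\frac{b_j(l)}{b_0(l)}\longrightarrow\frac{\log Q}{\log\beta_j}.
\end{equation}

\textbf{Step 2:} We show that $x_0$ is transcendental over $K(x_1)$. Let $\fq$ be the ideal of relations of $(x_0,x_1)$, and let $Y$ be its zero set. Fix one $\sigma_l$ and put $b:=l-l_0$. For $R\in\fq$, applying $\sigma_l$ gives $R(x_0^{Q^b},\Theta_1^b(x_1))=0$. After clearing denominators, this is again a relation in $\fq$. Hence for $u\in K$,
\begin{equation}\label{E:Invariant}
(u,e_{1,i})\in Y\quad\Longrightarrow\quad(u^{Q^b},e_{1,i+b})\in Y.
\end{equation}

Suppose that some $R\in\fq$ has $R(X,x_1)\neq0$. Then there is an infinite set $\cN'\in\fu$, contained in one residue class modulo $b$, such that
\[
\bigl(z^{Q^{i_0(n)}},e_{1,n}\bigr)\in Y\quad\text{and}\quad R(X,e_{1,n})\neq0\qquad\text{for all }n\in\cN'.
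\]
If $n\leq n'$ both lie in $\cN'$, then \eqref{E:Invariant} shows that $z^{Q^{n'+i_0(n)-n}}$ is a root of $R(X,e_{1,n'})$. By \eqref{E:Drift}, the number of distinct roots obtained in this way tends to infinity with $n'$. This is impossible for non-zero polynomials of bounded degree.

\textbf{Step 3:} We adjoin the orbits of type (I). Suppose that the proposition fails for $\fu$. Let $j$ be least such that $x_0$ is algebraic over $K(x_1,\dots,x_j)$. By Step 2 we have $j\geq2$, so the limit in \eqref{E:Ratio} is irrational. We can thus choose $l,l'\in\Lambda$, with $b_j(l)$ and $b_j(l')$ positive, such that
\[
c:=b_0(l)b_j(l')-b_0(l')b_j(l)\neq0.
\]

Extend $\sigma_l$ and $\sigma_{l'}$ to an algebraic closure $\overline\Omega$. Let $L\subseteq\overline\Omega$ be the algebraic closure of $K(x_1,\dots,x_{j-1})$. Both maps send $L$ into itself. They are bijective on $L$ and on $\overline\Omega$, since these fields are algebraically closed and have finite transcendence degree over $K$. The automorphism $\phi:=\sigma_{l'}^{-b_j(l)}\sigma_l^{b_j(l')}$ satisfies
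\[
\phi(L)=L,\qquad\phi(x_j)=x_j,\qquad\phi(x_0)=x_0^{Q^c}.
\]
So $\phi$ preserves $L(x_j)$, and also its separable closure in $\overline\Omega$.

Some $p$-power of $x_0$ is separable over $L(x_j)$. Applying powers of $\phi$ or $\phi^{-1}$, we see that every $p$-power root of $x_0$ is separable over $L(x_j)$. These roots are purely inseparable over $L(x_j,x_0)$, so they all belong to this finitely generated extension of $L$. But $x_0$ is transcendental over $L$ by the choice of $j$, so its $p$-power roots generate an extension of $L$ that is not finitely generated. This is a contradiction.
\end{proof}

\section{Algebraic independence of periods and logarithms}\label{S:AlgInd}

\subsection{A valued ultrapower}\label{S:Ultra}
Fix a non-principal ultrafilter $\fu$. For $y=(y_n)$ in $\CC_\infty^\fu$ and in $K^\fu$, respectively, put
\[
\nu(y):=\lim_\fu\frac{v(y_n)}{S_n}\in[-\infty,\infty],\qquad
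\hh(y):=\lim_\fu\frac{h(y_n)}{S_n}\in[0,\infty].
\]
The set $\{\nu>-\infty\}$ is a valuation ring with maximal ideal $\{\nu=\infty\}$. On its residue field, $\nu$ induces a real valuation. We let $\KK$ be the completion of this residue field.

By \eqref{E:Liouville} and \eqref{E:Height}, the set $H:=\{y\in K^\fu:\hh(y)<\infty\}$ is a field, and
\begin{equation}\label{E:LiouvilleH}
|\nu(y)|\leq\hh(y),\qquad y\in H^\times.
\end{equation}
Thus $H$ embeds in $\KK$. So does $\CC_\infty$, through constant sequences, and the two embeddings agree on $K$. We regard both as subfields of $\KK$.

The elements with $\hh=0$ form a subfield of $H$ containing $K$, on which $\nu$ is trivial. Let $K_0$ be any subfield of it. A formal power series over $K_0$ can be evaluated in $\KK$ at any tuple of elements of positive valuation.

\subsection{A transcendence criterion}

\begin{proposition}\label{P:Criterion}
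Let $U_1,\dots,U_d\in H$ be algebraically independent over $K_0$, with $d\geq1$ and $\nu(U_j)>0$ for all $j$. Then evaluation at $U$ is injective on $K_0[[X]]=K_0[[X_1,\dots,X_d]]$. If $f_1,\dots,f_s\in K_0[[X]]$ are algebraically independent over $K_0(X)$, then $f_1(U),\dots,f_s(U)$ are algebraically independent over $H$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_m\in H$ be algebraically independent over $K_0(U)$, where $m\geq0$. We claim that $F(U,y)\neq0$ for every non-zero $F\in K_0[[X]][Y_1,\dots,Y_m]$.

The case $m=0$ is the injectivity. The claim also gives the second assertion. Indeed, if the $f_j(U)$ were dependent over $H$, they would be dependent over $K_0(U,y)$ for some such $y$. A non-trivial relation $R(U,y,f(U))=0$ over $K_0$ would then contradict the claim for $F=R(X,Y,f(X))$.

Suppose that $F\neq0$ and $F(U,y)=0$. Let $e$ bound the degree of $F$ in each $Y_j$. Write $\ord$ for the order of vanishing at $X=0$, which is additive on products. Put
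\[
\varepsilon:=\min_j\nu(U_j),\qquad c_1:=\sum_j\hh(U_j),\qquad c_2:=\sum_j\hh(y_j).
\]
Choose a positive integer $D$ with $\varepsilon D>c_1$, and set $N:=(e+1)^mD^d$.

For $M\geq1$ we seek $P_0,\dots,P_N\in K_0[X,Y]$, not all zero, of degree less than $M$ in each $X_j$ and at most $N$ in each $Y_j$, such that
\[
\ord\sum_{j=0}^NP_jF^j\geq DM.
\]
There are $(N+1)^{m+1}M^d$ unknown coefficients. The number of linear conditions is at most
\[
\bigl(N(e+1)+1\bigr)^m(DM)^d\leq N(N+1)^mM^d,
\]
so a solution exists.

Let $j_0$ be least with $P_{j_0}\neq0$, and put $E:=\sum_{j\geq j_0}P_jF^{j-j_0}$. Then $\ord E\geq DM-N\ord F$, and $E$ has degree at most $N(e+1)$ in each $Y_j$. By \eqref{E:LiouvilleH},
\[
\nu\bigl(E(U,y)\bigr)\geq\varepsilon(DM-N\ord F)-N(e+1)c_2.
\]
On the other hand, $E(U,y)=P_{j_0}(U,y)$ is a non-zero element of $H$. Hence \eqref{E:Height} and \eqref{E:LiouvilleH} give
\[
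\nu\bigl(E(U,y)\bigr)\leq Mc_1+Nc_2.
\]
Since $\varepsilon D>c_1$, the two bounds are incompatible for large $M$.
\end{proof}

The coordinates of an orbit need not be algebraically independent. The next lemma lets us replace them by independent ones.

\begin{lemma}\label{L:Parameters}
Let $W$ be a finite tuple of elements of $H$ of positive valuation. There are $V_1,\dots,V_d\in K_0[W]$, with $d\geq0$, that have positive valuation, are algebraically independent over $K_0$, and have the following property. For each $G\in K_0[[w]]$, the element $G(W)$ is integral over the ring $\{f(V):f\in K_0[[X_1,\dots,X_d]]\}$.
\end{lemma}

\begin{proof}
The ideal $(W)$ of $K_0[W]$ consists of the elements of positive valuation. It is maximal, with residue field $K_0$. Let $\cO$ be the localization at this ideal, and choose a system of parameters $V_1,\dots,V_d$ of $\cO$ inside $(W)$. These elements are algebraically independent over $K_0$ \cite[Cor.~11.21]{AM}. Since $\cO/(V)$ has finite dimension over $K_0$, the completion $\widehat\cO$ is a finite module over $K_0[[X_1,\dots,X_d]]$, acting through $X_j\mapsto V_j$ \cite[Thm.~8.4]{Matsumura}.

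The inclusion $\cO\to\KK$ is continuous for the topology of the maximal ideal. It therefore extends to a homomorphism $\widehat\cO\to\KK$, whose image contains every $G(W)$.
\end{proof}

\subsection{Linear disjointness}

\begin{proposition}\label{P:Main}
Let $\xi_1,\dots,\xi_a\in\cP$ be algebraically independent over $\ok$, and let $\eta_1,\dots,\eta_b\in\cF$. There exist $K$ and $Q$ with the following property. Every thick set belongs to a non-principal ultrafilter for which $\xi_1,\dots,\xi_a$ are algebraically independent over the subfield $H(\eta_1,\dots,\eta_b)$ of $\KK$.
\end{proposition}

\begin{proof}
Algebraic independence is unaffected by algebraic extensions of the ground field. We may therefore assume that the $\eta_j$ are orbit values of type (F) or (I). Period vectors can be concatenated, so the $\xi_j$ are algebraic over $\ok(\psi(\theta))$ for a single period vector $\psi$. After enlarging the tuple $\xi$, we may assume that $a=\trdeg_{\ok}\ok(\psi(\theta))$. The entries of $\psi(\theta)$ are then algebraic over $k(\xi)$, and it suffices to prove that
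\begin{equation}\label{E:Goal}
\trdeg_{H(\eta)}H\bigl(\eta,\psi(\theta)\bigr)\geq a.
\end{equation}

Take $z$, $\Gamma$, and $A_i$ from Lemma~\ref{L:Period}, and let $K$ contain all the data. An orbit value of scale $(iQ^i)$ also has scale $(iQ^{mi})$ for each $m\geq1$, as one sees by keeping every $m$-th term of the orbit. So we may use one $Q$ for $\psi$ and for all the orbits of type (F). We concatenate the latter into a single orbit, which may be empty. We are now in the setting of \S\ref{S:Sync}, and we choose $\fu$ by Proposition~\ref{P:Frobenius}.

Let $T$ and $W$ collect the $T$-coordinates and the $w$-coordinates of $x_1,\dots,x_g$, and put $K_0:=K(T)$. Since $S_{j,i_j(n)}$ is comparable to $S_n$, the function $\hh$ vanishes on $K_0$. For the same reason, $x_0$ and the entries of $W$ lie in $H$ and have positive valuation. By \eqref{E:Expansion}, each $\eta_j$ is equal in $\KK$ to an $H$-linear combination of elements $G(W)$ with $G\in K_0[[w]]$. By Lemma~\ref{L:Period} and \eqref{E:GammaTail},
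\begin{equation}\label{E:GammaInK}
\Gamma(x_0)=A\psi(\theta)\quad\text{in }\KK^N,
\end{equation}
where $A\in\GL_N(H)$ is the class of $(A_{i_0(n)})_n$.

Let $V_1,\dots,V_d$ be given by Lemma~\ref{L:Parameters}. Since $x_0$ is transcendental over $K_0(W)$, Proposition~\ref{P:Criterion} applies to $U=(x_0,V_1,\dots,V_d)$. We call the corresponding variables $X_0,X_1,\dots,X_d$. By the lemma, the $\eta_j$ are algebraic over the field generated over $H$ by finitely many values $f(V)$. Among these series $f$, choose a maximal family $f_1,\dots,f_s$ that is algebraically independent over $K_0(X_1,\dots,X_d)$. As evaluation is injective, the $\eta_j$ are algebraic over
\[
H':=H\bigl(f_1(V),\dots,f_s(V)\bigr).
\]

Since $\Gamma(z)=A_0\psi(\theta)$, we may number the entries of $\Gamma$ so that $\Gamma_1(z),\dots,\Gamma_a(z)$ are algebraically independent over $K$. Then $\Gamma_1(X_0),\dots,\Gamma_a(X_0)$ are algebraically independent over $K(X_0)$, because a relation with coprime coefficients in $K[X_0]$ stays non-trivial at $X_0=z$. They remain independent over $L(X_0)$ for every field $L\supseteq K$, as one sees by expanding a relation in a $K$-basis of $L$. Take for $L$ the fraction field of $K_0[[X_1,\dots,X_d]]$. We find that
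\[
f_1,\dots,f_s,\ \Gamma_1(X_0),\dots,\Gamma_a(X_0)
\]
are algebraically independent over $K_0(X_0,\dots,X_d)$.

By Proposition~\ref{P:Criterion}, the elements $\Gamma_1(x_0),\dots,\Gamma_a(x_0)$ are algebraically independent over $H'$, and hence over $H(\eta)$. Now \eqref{E:Goal} follows from \eqref{E:GammaInK}.
\end{proof}

\begin{theorem}\label{T:Disjoint}
Elements of $\cP$ that are algebraically independent over $\ok$ are algebraically independent over $\cF$. The fields $\cP$ and $\cF$ are linearly disjoint over $\ok$.
\end{theorem}

\begin{proof}
A relation over $\cF$ has finitely many coefficients $\eta_j$, and it remains valid under the embedding $\CC_\infty\subseteq\KK$. So the first assertion follows from Proposition~\ref{P:Main}, applied to the thick set $\NN$. Over an algebraically closed field, algebraically disjoint extensions are linearly disjoint \cite[Ch.~VIII, \S4]{Lang}.
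\end{proof}

The freedom to choose the thick set gives a quantitative statement. It says that a polynomial over $\cF$ cannot be very small at a tuple of independent periods unless all its coefficients are very small. The constant is not effective.

\begin{theorem}\label{T:Measure}
Let $\xi$ and $\eta$ be as in Proposition~\ref{P:Main}, and let $D\geq1$. There is $C>0$ such that
\[
v\bigl(P(\xi,\eta)\bigr)\leq C\Bigl(1+\deg_\theta P+\max\bigl\{0,v(P(X,\eta))\bigr\}\Bigr)
\]
for every $P\in\FF_q[\theta][X_1,\dots,X_a,Y_1,\dots,Y_b]$ of total degree at most $D$ in $X,Y$ with $P(X,\eta)\neq0$.
\end{theorem}

\begin{proof}
Suppose not. Then there are polynomials $P_j$ with $v_j/m_j\to\infty$, where $v_j$ is the left-hand side and $m_j$ is the factor multiplying $C$. Each $v_j$ is finite by Theorem~\ref{T:Disjoint}. Only finitely many $P$ have bounded degree in $\theta$, so $m_j\to\infty$. Passing to a subsequence, we may assume that the intervals $[m_j,\sqrt{m_jv_j}]$ are disjoint.

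Take $K$ and $Q$ from Proposition~\ref{P:Main}. Let $\cN$ be the set of $n$ for which $S_n$ lies in one of these intervals, say the one with index $j(n)$. Since $S_{n+1}/S_n$ is bounded, $\cN$ is thick. Choose an ultrafilter containing $\cN$ as in the proposition.

The coefficients of $P_{j(n)}$ have height $O(S_n)$, so they define a polynomial $P^*\in H[X,Y]$. Some coefficient of $P^*(X,\eta)$ has $\nu\leq1$, and hence $P^*(X,\eta)\neq0$ in $\KK[X]$. But $v_{j(n)}/S_n\to\infty$, so $P^*(\xi,\eta)=0$ in $\KK$. This contradicts the independence of $\xi$ over $H(\eta)$.
\end{proof}

\begin{remark}\label{R:Sharp}
By Lemma~\ref{L:Period} and \eqref{E:GammaTail}, every entry of $\psi(\theta)$ is an orbit value of scale $(Q^i)$. One takes $w_i=z^{Q^i}$, and for $y_i$ a row of $A_i^{-1}$. These scales must therefore be excluded from $\cF$.

On the other hand, our proofs remain valid if $iQ^i$ is replaced throughout by $i^\gamma Q^i$, for one fixed real $\gamma>0$. Indeed, \eqref{E:Drift} and \eqref{E:Steps} still hold. Consequently, for $\gamma\geq0$ and $\beta>1$, the field generated over $\ok$ by the orbit values of scale $(i^\gamma\beta^i)$ is linearly disjoint from $\cP$, except possibly when $\gamma=0$ and $\beta$ is a rational power of $p$.
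\end{remark}

\subsection{Application to Drinfeld logarithms}\label{S:App}
We first place the quantities \eqref{E:Quantities} in $\cP$, using Anderson generating functions as in \cite{CP1,CP2}.

\begin{lemma}\label{L:LogsInP}
Let $\rho$ be a Drinfeld $\FF_q[t]$-module of rank $r$ over $\ok$, and suppose that $\exp_\rho(\lambda)\in\ok$. Then $\lambda,F_\tau(\lambda),\dots,F_{\tau^r}(\lambda)$ lie in $\cP$.
\end{lemma}

\begin{proof}
Write $\exp_\rho(X)=\sum_i\alpha_iX^{q^i}$, and put
\[
f(t):=\sum_{m\geq0}\exp_\rho\Bigl(\frac{\lambda}{\theta^{m+1}}\Bigr)t^m=\sum_{i\geq0}\frac{\alpha_i\lambda^{q^i}}{\theta^{q^i}-t}.
\]
For large $m$, the element $\lambda/\theta^m$ is the value of the logarithm series of $\rho$ at the algebraic point $\exp_\rho(\lambda/\theta^m)$. Hence $\lambda$ and the coefficients of $f$ lie in one finite extension of $k_\infty$. For $j\geq1$ the series $f^{(j)}$ converges at $\theta$, and comparison with the Taylor series of $F_{\tau^j}$ gives $f^{(j)}(\theta)=F_{\tau^j}(\lambda)$.

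The functional equation of $\exp_\rho$ yields
\begin{equation}\label{E:AGF}
\kappa_1f^{(1)}+\dots+\kappa_rf^{(r)}=(t-\theta)f+\exp_\rho(\lambda).
\end{equation}
Twist this equation once. It shows that $\psi:=(1,f^{(1)},\dots,f^{(r)})^{\mathrm{tr}}$ satisfies $\psi^{(1)}=B\psi$, where $B\in\Mat_{r+1}(\ok[t])$ has determinant $\pm(t-\theta^q)/\kappa_r^q$. So $\psi$ is a period vector. Finally, \eqref{E:AGF} at $t=\theta$ gives $\lambda=\exp_\rho(\lambda)-\sum_j\kappa_jF_{\tau^j}(\lambda)$.
\end{proof}

\begin{theorem}\label{T:LogMain}
Let $\rho$ be a Drinfeld $\FF_q[t]$-module of rank $r$ over $\ok$. Suppose that $\lambda_1,\dots,\lambda_m\in\CC_\infty$ are linearly independent over $K_\rho$ and that each $\exp_\rho(\lambda_i)$ lies in $\ok$. Then the $rm$ quantities
\[
\lambda_i,\ F_\tau(\lambda_i),\ \dots,\ F_{\tau^{r-1}}(\lambda_i),\qquad1\leq i\leq m,
\]
are algebraically independent over $\cF$, and in particular over $\cE$.
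\end{theorem}

\begin{proof}
They lie in $\cP$ by Lemma~\ref{L:LogsInP}, and they are algebraically independent over $\ok$ by Theorem~\ref{T:CP}. Apply Theorem~\ref{T:Disjoint} and Proposition~\ref{P:EOrbit}.
\end{proof}

The same reasoning applies to $t$-motives. Let $M$ be a $t$-motive in the sense of \cite{Papanikolas}, given by $\Phi\in\Mat_N(\ok[t])$ with $\det\Phi=c(t-\theta)^s$ and $c\in\ok^\times$. Let $\Psi$ be an invertible matrix over the Tate algebra with $\Psi^{(-1)}=\Phi\Psi$.

\begin{corollary}
The transcendence degree of $\cF(\Psi(\theta))$ over $\cF$ equals the dimension of the Galois group of $M$.
\end{corollary}

\begin{proof}
By \cite[Prop.~3.1.3]{ABP}, the entries of $\Psi$ are entire and have coefficients in a finite extension of $k_\infty$. Its columns are thus period vectors, with $B=(\Phi^{(1)})^{-1}$. By \cite[Thm.~1.1.7]{Papanikolas}, the dimension of the Galois group is $\trdeg_{\ok}\ok(\Psi(\theta))$. Now apply Theorem~\ref{T:Disjoint}.
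\end{proof}

Thus every independence theorem obtained by computing such a Galois group, including those of \cite{Namoijam,MN}, holds over $\cF$.

\end{document}
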